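\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Or}{\mathrm O}

\title{Smoothly Knotted Lagrangian Spheres and Relations between Dehn Twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every Lagrangian sphere in a K\"ahler Enriques surface is homotopic to infinitely many Lagrangian spheres, no two of which are smoothly isotopic. In the Milnor fibers of $x^2+y^3+z^k$, $k=8,9,10$, we find such families whose members are also topologically isotopic. Our argument first shows that isotopies between these spheres would produce a smooth $K3$-bundle over a torus with prescribed unipotent monodromy. We then exclude such bundles by Seiberg--Witten and $\mathrm{Pin}^-(2)$-monopole theory over the universal cover of the base. In the opposite direction, for every closed simply-connected $4$-manifold with $b^\pm\geq3$ and $b^2\geq 9$, we show that after two stabilizations the smooth mapping class group splits over the orthogonal group, compatibly with Dehn twists.
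\end{abstract}

\section{Introduction}

Smooth bundles of $4$-manifolds obey constraints that cannot be seen in homology. Lin, Majewski and Rzemieniecki \cite{LMR} use one of these, a spinnability theorem for bundles with fiber $E(2)$ or $E(4)$, to rule out smooth Cayley fibrations of full-holonomy $\mathrm{Spin}(7)$-manifolds. They point to the topology of $\mathrm{BDiff}(F)$ as the wider problem. Its most basic part asks which relations between diffeomorphisms that hold in homology also hold up to isotopy. We study this question for Dehn twists along $2$-spheres, the local monodromies of Lefschetz fibrations.

The question is tied to the Lagrangian knot problem of Eliashberg and Polterovich \cite{EP}: must homotopic Lagrangian surfaces in a symplectic $4$-manifold be smoothly isotopic? For tori the answer is negative, by Vidussi \cite{Vid} and Fintushel--Stern \cite{FS}. Their invariants come from sums and surgeries along the torus and do not apply to spheres. For spheres there are uniqueness theorems in rational surfaces \cite{Hind,LW}, and the symplectically knotted spheres of Seidel \cite{Sei99} are all smoothly isotopic. Our main result gives a negative answer for spheres.

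\begin{mainthm}\label{A}
\leavevmode
\begin{enumerate}
\item Let $Y$ be an Enriques surface with a K\"ahler form $\omega$, and let $S\subset Y$ be any Lagrangian sphere. There is a symplectomorphism $\psi$ such that the Lagrangian spheres $\psi^n(S)$, $n\in\Z$, are homotopic but pairwise not smoothly isotopic. Such a sphere $S$ exists whenever $[\omega]$ is orthogonal to an integral class of square $-2$.
\item Let $W$ be the Milnor fiber of $x^2+y^3+z^k$ with $k\in\{8,9,10\}$. Let $S\subset W$ be any Lagrangian sphere with simply-connected complement, for instance a vanishing cycle. There is a compactly supported symplectomorphism $\psi$ such that the Lagrangian spheres $\psi^n(S)$, $n\in\Z$, are topologically isotopic but pairwise not smoothly isotopic.
\end{enumerate}
\end{mainthm}

To our knowledge, (1) gives the first smoothly knotted Lagrangian spheres in a closed symplectic $4$-manifold, and (2) the first smoothly knotted vanishing cycles. We do not know whether the spheres in (1) are topologically isotopic, and we do not treat manifolds that are both closed and simply connected.

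The proof is by contradiction. An isotopy from $\psi^m(S)$ to $S$ makes $\psi^m$ commute with the twist along $S$, and commuting mapping classes give bundles over tori. We arrange for the monodromy to consist of Eichler transvections $E(a,p)$, defined in \eqref{transvection}, of the following kind. In a lattice with $b^+=d$, call $E(a_1,p_1),\dots,E(a_d,p_d)$ \textbf{obstructed} if the $a_i$ are linearly independent and there is a vector $r$ such that, for all $i,j$,
\[
a_i\cdot a_j=a_i\cdot p_j=a_i\cdot r=0,\qquad p_i\cdot p_j=0\ \ (i\neq j),\qquad r^2=-2,\qquad r\cdot p_i\neq0 .
\]
Nonzero powers of an obstructed tuple are again obstructed. Let $K$ be the $K3$ manifold and $\Lambda=H^2(K;\Z)$. For an Enriques involution $\iota$, let $\Lambda^\pm$ be its eigenlattices. Then $b^+(\Lambda)=3$ and $b^+(\Lambda^-)=2$.

\begin{mainthm}\label{B}
\leavevmode
\begin{enumerate}
\item No smooth $K$-bundle over $T^2$ with structure group the centralizer of $\iota$ has an obstructed pair as its monodromy on $\Lambda^-$.
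\item No smooth $K$-bundle over $T^3$ has an obstructed triple as its monodromy on $\Lambda$.
\end{enumerate}
\end{mainthm}

The mechanism is wall crossing, as in Baraglia's constraints on families and his work on $K3$-bundles \cite{Bar21,Bar23}. Here the monodromy moves the relevant class $2r$ through an infinite orbit, so it defines no moduli space over the torus. We work over the universal cover instead, and show that the moduli space there is compact and has an odd number of boundary points. Ruberman \cite{Rub} used infinite orbits in a related way over the circle. For (1) we use Nakamura's $\mathrm{Pin}^-(2)$-monopoles \cite{Nak}.

Our last result shows that the failure of relations between twists is an unstable phenomenon, with a uniform bound. Write $X_n=X\#n(S^2\times S^2)$, and let $\Gamma(X)$ be the group of isotopy classes of orientation-preserving diffeomorphisms relative to the boundary.

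\begin{mainthm}\label{C}
Let $X$ be a compact, oriented, simply-connected smooth $4$-manifold, closed or bounded by an integral homology sphere, with $b^\pm(X)\geq3$ and $b^2(X)\geq9$. Then
\[
\Gamma(X_2)\longrightarrow \Or(H_2(X_2;\Z))
\]
has a homomorphic section. Its image contains the Dehn twist along every non-characteristic sphere of square $\pm2$ in $X_1$. In particular, a product of such twists on $X$ that acts trivially on homology is isotopic to the identity after two stabilizations.
\end{mainthm}

Surjectivity is Wall's theorem \cite{Wall64}. Baraglia \cite{Bar26} found sections for $\#^n\mathbb{CP}^2$ and showed that $2\mathbb{CP}^2\#n\overline{\mathbb{CP}}{}^2$, $n\geq11$, has none, so some hypothesis on $b^\pm$ is needed. Orthogonal group sections are also the subject of a recent preprint of Liu \cite{Liu}. We have not been able to compare the statements, and it may overlap with Theorem \ref{C}. The number two in the last assertion is optimal. Indeed, the boundary twist of a punctured $K3$ surface, whose nontriviality is equivalent to the $K3$ case of spinnability, is the product of the twists in a pencil of quartics, and it survives one stabilization \cite{Lin}. The proof of Theorem \ref{C} is independent of Theorems \ref{A} and \ref{B}.

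\section{Background on Dehn Twists}

A smoothly embedded sphere $S\subset X$ of square $\pm2$ determines a \textbf{Dehn twist} $\tau_S\in\Gamma(X)$. We use the following standard facts \cite{Sei08}. The case of square $+2$ follows by reversing orientation.
\begin{itemize}
\item The class $\tau_S$ depends only on the isotopy class of the unoriented submanifold $S$. It satisfies $\tau_S^2=1$ and $g\tau_Sg^{-1}=\tau_{g(S)}$, and it acts on homology as the reflection $\sigma_{[S]}$.
\item Twists along disjoint spheres commute. If two spheres of equal square meet transversely in one point, their twists satisfy the braid relation.
\item If $S$ is Lagrangian, then $\tau_S$ is represented by a symplectomorphism supported near $S$.
\end{itemize}

We identify homology and cohomology of closed manifolds. We write $U$ for the hyperbolic plane and take root lattices to be negative-definite. For $a^2=a\cdot p=0$, the \textbf{Eichler transvection} is the isometry
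\begin{equation}\label{transvection}
E(a,p)x=x+(x\cdot a)p-(x\cdot p)a-\tfrac12p^2(x\cdot a)a .
\end{equation}
It is additive in $p$, and $E(-a,p)=E(a,-p)$. A direct computation gives
\begin{equation}\label{two reflections}
\sigma_{p+a}\sigma_p=E(a,\mp p)\qquad\text{if }p^2=\pm2 .
\end{equation}
For an obstructed tuple, the maps $E(a_i,t_ip_i)$ with $t_i\in\R$ commute with one another.

\section{Realizing Obstructed Tuples}

In this section we construct the diffeomorphisms to which Theorem \ref{B} will be applied.

\subsection{Enriques surfaces}

Let $\pi\colon K\to Y=K/\iota$ be the universal cover, and let $\ell$ be the nontrivial local system on $Y$ with fiber $\Z$. With $\Lambda_0=U\oplus E_8$, there is an identification \cite[Chapter VIII]{BHPV}
\[
\Lambda=U\oplus\Lambda_0\oplus\Lambda_0,\qquad \iota(u,x,y)=(-u,y,x).
\]
Thus $\Lambda^+\cong\Lambda_0(2)$ and $\Lambda^-\cong U\oplus\Lambda_0(2)$. Let $e_0,f_0$ be the standard basis of the first summand. The next computation is close to one of Beauville \cite{Bea}.

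\begin{lemma}\label{twisted lattice}
The image $\Lambda^\ell\subset\Lambda^-$ of $\pi^*\colon H^2(Y;\ell)\to\Lambda$ is
\[
\Lambda^\ell=\{(me_0+nf_0,x,-x): m\equiv n \bmod 2\}\cong I_{2,10}(2).
\]
In particular, it contains $p-\iota p$ for every $p\in\Lambda$.
\end{lemma}

\begin{proof}
The sequence $0\to\ell\to\pi_*\Z\to\Z\to0$ shows that $\Lambda^\ell$ is the kernel of the transfer $\pi_*\colon\Lambda\to H^2(Y;\Z)$. Let $\lambda=(me_0+nf_0,x,-x)\in\Lambda^-$. Then $\pi_*\lambda$ is torsion, so it is $0$ or the canonical class, which reduces to $w_2(Y)$.

Since $\sigma(Y)=-8$, Rokhlin's theorem gives $w_2(Y)\neq0$. Choose $\alpha\in H^2(Y;\Z_2)$ with $\alpha^2=w_2(Y)\alpha=1$. Then $\pi_*\lambda=0$ if and only if $\lambda\cdot\pi^*\alpha=0$. The class $\pi^*\alpha$ is $\iota$-invariant, so it is the reduction of some $(u,y,y)$. Its Pontryagin square evaluates to twice that of $\alpha$, which is odd. Hence $u^2\equiv2\pmod4$, so $u\equiv e_0+f_0$ and $\lambda\cdot\pi^*\alpha\equiv m+n\pmod 2$.

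Finally, $\Lambda^\ell(\frac12)=\langle1\rangle\oplus\langle-1\rangle\oplus\Lambda_0$ is odd and unimodular of signature $(2,10)$.
\end{proof}

\begin{lemma}\label{Enriques symplectic}
Let $\omega$ be a K\"ahler form on $Y$.
\begin{enumerate}
\item Every transvection $E(a,m)$ with $a,m\in\Lambda^-$ is induced by a lift of a symplectomorphism of $(Y,\omega)$.
\item If $[\omega]$ is orthogonal to a class of square $-2$, then $(Y,\omega)$ contains a Lagrangian sphere.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\kappa=\pi^*[\omega]$. Take the component of the period domain of $\Lambda^-$ containing the period of $K$, and remove the hyperplanes $w^\perp$ for all $w\in\Lambda$ with $w^2=-2$ and $w\cdot\kappa=0$. These form a locally finite family of proper analytic subsets, because $\Lambda^+$ has no vector of square $-2$. Hence the complement $\mathcal D$ is connected.

By the Torelli theorem and surjectivity of the period map \cite[Chapter VIII]{BHPV}, each point of $\mathcal D$ is the period of a unique marked $K3$ surface on which $\kappa$ is a K\"ahler class. These surfaces form a family, and the isometry $\iota$ is induced by a fiberwise holomorphic involution. The family is equivariantly trivial along paths, so the involution is free on every fiber. The Ricci-flat K\"ahler forms in the class $\kappa$ are invariant. By Moser's theorem, a path in $\mathcal D$ therefore gives a symplectomorphism between the quotient surfaces, with a lift that respects the markings. Moser's theorem also lets us assume that $\omega$ is Ricci-flat.

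(1) The isometry $E(a,m)$ commutes with $\iota$, fixes $\kappa$ and is unipotent, so it preserves $\mathcal D$. Changing the marking of $K$ by it gives a second point of $\mathcal D$. A path between the two points gives the required symplectomorphism.

(2) Let $x\in\Lambda_0$ be the given class, and put $p=(0,x,0)$ and $p_1=p-\iota p$. Then $p\cdot\kappa=p\cdot\iota p=0$, and $p_1$ is primitive of square $-4$. Choose a very general $\omega_3\in\Lambda^-_\R$ of square $\kappa^2$ orthogonal to $p_1$, so that $\omega_3^\perp\cap\Lambda^-=\Z p_1$. Choose $\omega_2\in\Lambda^-_\R$ of the same square with $\omega_2\cdot\omega_3=0$ and $\omega_2\cdot p>0$.

The lattice $\Lambda\cap\langle\kappa,\omega_3\rangle^\perp$ is negative-definite. If $w$ is a vector of square $-2$ in it, then $w-\iota w=np_1$ with $n\neq0$, and $-8=(w+\iota w)^2-4n^2$. Hence $n=\pm1$ and $w\cdot\omega_2=\pm p\cdot\omega_2$. In particular, $[\omega_2+i\omega_3]\in\mathcal D$ for a suitable sign of $\omega_3$.

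Rotate the hyperk\"ahler structure on this fiber so that the K\"ahler class becomes $\omega_2$. Every irreducible curve is then a $(-2)$-curve of area $p\cdot\omega_2$. So the effective class $p$ is represented by a smooth rational curve $C$, which is Lagrangian for the original K\"ahler form. The involution is now antiholomorphic. Thus $\iota C$ is a different complex curve with $C\cdot\iota C=0$, and $C$ embeds in the quotient.
\end{proof}

\begin{prop}\label{Enriques data}
Let $S\subset(Y,\omega)$ be a Lagrangian sphere. There are symplectomorphisms $\chi,\psi$ with the following properties, where $S'=\chi(S)$ and $u=\tau_{S'}\tau_S$. Suitable lifts of $u$ and $\psi$ act on $\Lambda$ by commuting transvections which form an obstructed pair on $\Lambda^-$. The lift of $\psi$ fixes the classes of the lifts of $S$ and $S'$.
\end{prop}

\begin{proof}
The sphere has two disjoint lifts, with classes $p$ and $\iota p$. So $p_1=p-\iota p\in\Lambda^\ell$ has square $-4$. In $I_{2,10}$ it has square $-2$, and it is not characteristic since the signature is $-8$. By Wall's transitivity theorem \cite{Wall62}, it is the difference of two negative vectors of a standard basis. Hence there are $r,a_1,a_2\in\Lambda^\ell$ with $r^2=-2$ and $r\cdot p_1=2$, such that $a_1,a_2$ span an isotropic plane orthogonal to $r$ and $p_1$. Put $p_2=2r+p_1$. Then $p_1\cdot p_2=0$ and $r\cdot p_2=-2$, so the pair $E(a_i,p_i)$ is obstructed.

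Let $\chi$ and $\psi$ realize $E(a_1,-r)$ and $E(a_2,p_2)$. Since $p\cdot\lambda=\frac12p_1\cdot\lambda$ for $\lambda\in\Lambda^-$, the lifts of $S'$ have classes $p+a_1$ and $\iota p-a_1$, and $E(a_2,p_2)$ fixes all four classes. By \eqref{two reflections}, the product of the four lifted twists acts as
\[
\sigma_{p+a_1}\sigma_p\,\sigma_{\iota p-a_1}\sigma_{\iota p}=E(a_1,p)E(-a_1,\iota p)=E(a_1,p_1).\qedhere
\]
\end{proof}

\subsection{Milnor fibers}

The interior of $W$ is diffeomorphic to the affine surface $y^2=x^3+z^k-1$. This is the complement, in an elliptic $K3$ surface $K$, of the zero section and the fiber over $z=\infty$. For $k=8,9,10$ that fiber has type $IV^*$, $I_0^*$, $IV$, with root lattice $R=E_6,D_4,A_2$. The removed curves have simply-connected union, and they span $U\oplus R$. This sublattice is primitive because $R$ has no proper even overlattice. By Nikulin's uniqueness theorem \cite[Theorem 1.14.4]{Nik}, we may write
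\[
\Lambda=U\oplus 2U\oplus E_8\oplus E_8,\qquad H_2(W)=(U\oplus R)^\perp=2U\oplus E_8\oplus R' .
\]
Here $R$ lies in the last $E_8$, and $R'=A_2,D_4,E_6$ is its orthogonal complement there.

These singularities are not simple, simple elliptic or hyperbolic. Ebeling's theorem \cite{Ebe} therefore says that their monodromy group consists of all isometries of $H_2(W)$ that act trivially on the discriminant group and preserve the orientation of positive planes. It is transitive on the vectors $v$ with $v^2=-2$ and $v\cdot H_2(W)=\Z$. In particular, every Eichler transvection is induced by a product of symplectic twists along vanishing cycles.

\begin{prop}\label{Milnor data}
Let $S\subset W$ be a Lagrangian sphere with simply-connected complement. There are compactly supported symplectomorphisms $\chi,\psi$ of $W$, and a diffeomorphism $g$ of $K$ supported in any prescribed neighborhood of the fiber at infinity, with the following properties. If $S'=\chi(S)$ and $u=\tau_{S'}\tau_S$, then $u,\psi,g$ act on $\Lambda$ as an obstructed triple $E(a_i,p_i)$. The vectors $a_2,p_2\in H_2(W)$ are orthogonal to $[S]$ and $[S']$.
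\end{prop}

\begin{proof}
Since $H_1(W\setminus S)=0$, the class $p_1=[S]$ satisfies $p_1\cdot H_2(W)=\Z$. By transitivity we may assume $p_1\in R'$. Let $p_3$ be a root of $R$. Two orthogonal roots of $E_8$ are the ends of an $A_3$-chain, so there is a root $r$ of the last $E_8$ with $r\cdot p_1=r\cdot p_3=1$.

There is $p_2\in R'$ with $p_2\cdot p_1=0$ and $r\cdot p_2\neq0$. Otherwise $r$ would pair with $R'$ as $-\frac12p_1$ does, although $p_1$ has odd product with some root of $R'$. Let $a_1,a_2$ span an isotropic plane in $2U$, and let $a_3$ be the fiber class. The resulting triple is obstructed.

Choose $m\in R'$ with $m\cdot p_1=-1$, and let $\chi,\psi$ realize $E(a_1,m)$ and $E(a_2,p_2)$. Then $[S']=p_1+a_1$, so $u$ acts as $E(a_1,p_1)$. Finally, $E(a_3,p_3)=\sigma_{p_3+a_3}\sigma_{p_3}$ lies in the affine Weyl group generated by the reflections in the components of the fiber at infinity. Take $g$ to be the corresponding product of twists.
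\end{proof}

\section{Proof of Theorem \ref{A}}

We now combine these constructions with Theorem \ref{B}.

\begin{proof}[Proof of Theorem \ref{A}]
Take $\chi,\psi,S',u$ from Proposition \ref{Enriques data} or \ref{Milnor data}. We claim that at least one of the sequences $\psi^n(S)$ and $\psi^n(S')$ consists of pairwise non-isotopic spheres. Suppose not. Then there is $m\geq1$ such that $\psi^m(S)$ is isotopic to $S$ and $\psi^m(S')$ is isotopic to $S'$. So $\psi^m$ commutes with $\tau_S$ and $\tau_{S'}$ in the mapping class group, and the commutator $[u,\psi^m]$ is isotopic to the identity.

In the Enriques case, lift this isotopy to $K$. It joins the commutator of the lifts to a deck transformation. That transformation acts trivially on $\Lambda$, so it is the identity. The two lifts define a bundle over $S^1\vee S^1$, and the isotopy extends it over $T^2$. This contradicts Theorem \ref{B}(1).

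In the Milnor case, the isotopy gives a $K$-bundle over $T^2$ whose transition functions are supported in a compact subset of the interior of $W$. Choose $g$ with support disjoint from this set. It acts fiberwise, and its mapping torus is a $K$-bundle over $T^3$ with monodromy $u,\psi^m,g$. This contradicts Theorem \ref{B}(2).

This proves the claim. If the second sequence is the one that works, replace $\psi$ by $\chi^{-1}\psi\chi$. Then the spheres $\psi^n(S)$ are pairwise not smoothly isotopic. In the Enriques case they have homologous lifts to $K$, so they are homotopic. Lemma \ref{Enriques symplectic}(2) completes the proof of (1).

For the topological isotopy in (2) we use two consequences of Orson--Powell \cite[Theorem A]{OP}. Let $V$ be a compact simply-connected $4$-manifold with nondegenerate intersection form. Every isometry of $H_2(V)$ that is trivial on the discriminant group is induced by a homeomorphism fixing $\partial V$. If $\partial V$ is connected, this homeomorphism is unique up to isotopy.

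Now $\psi$ acts as $E(a,q)$ with $a,q\in[S]^\perp$, and $[S]^\perp$ is the second homology of the exterior $V$ of $S$. Realize $E(a,q)$ on $V$ and extend by the identity. This gives a homeomorphism of $W$ that fixes $S$ and acts on homology as $\psi$ does. It is topologically isotopic to $\psi$, so $\psi(S)$ is topologically isotopic to $S$. The same follows for all powers.

Finally, a vanishing cycle has simply-connected complement, because it meets another vanishing cycle transversely in one point.
\end{proof}

\section{Proof of Theorem \ref{B}}

Suppose that one of the two bundles exists. We treat them together, putting $(d,H)=(2,\Lambda^-_\R)$ in case (1) and $(d,H)=(3,\Lambda_\R)$ in case (2).

\subsection{The period map over the universal cover}

Choose a fiberwise metric, invariant under $\iota$ in case (1). Pull the bundle back to $\R^d$ and trivialize it there, equivariantly in case (1). We obtain metrics $g_t$, $t\in\R^d$, which up to isometry range over a compact family. Let $H_t^+\subset H$ be the $d$-plane of self-dual harmonic forms, and let $r^+(t)$ be the orthogonal projection of $r$ to it.

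\begin{lemma}\label{degree}
We have $|r^+(t)|\to\infty$ as $|t|\to\infty$. Any compactly supported perturbation of the section $r^+$ that is transverse to zero has an odd number of zeros.
\end{lemma}

\begin{proof}
Put $\gamma^t=\prod_iE(a_i,t_ip_i)$. With a suitable convention for deck transformations, $H^+_{t+n}=\gamma^nH_t^+$ for $n\in\Z^d$. Hence $\Pi_t=\gamma^{-t}H_t^+$ is a periodic family of maximal positive subspaces. The isometry $\gamma^{-t}$ identifies $r^+(t)$ with the projection to $\Pi_t$ of
\[
\gamma^{-t}r=r+\sum_it_i(r\cdot p_i)a_i .
\]
The span $A$ of the $a_i$ is isotropic of dimension $d$, and $\Pi_t^\perp$ is negative-definite. So the projection $A\to\Pi_t$ is an isomorphism. By periodicity, it and its inverse are uniformly bounded. In this trivialization,
\[
r^+(t)=\sum_it_i(r\cdot p_i)a_i+O(1).
\]
Since every $r\cdot p_i$ is nonzero, this is a proper map $\R^d\to A$ of degree $\pm1$.
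\end{proof}

\subsection{The monopole equations}

In case (2) we use the Seiberg--Witten equations on $K$ for the $\mathrm{spin}^c$ structure with $c_1=2r$. The Dirac operator has complex index
\[
\tfrac18\bigl(c_1^2-\sigma(K)\bigr)=\tfrac18(-8+16)=1,
\]
and reducible solutions have stabilizer $S^1$. The expected dimension for a single metric is $2-(1+3)=-2$.

In case (1) we use the $\mathrm{Pin}^-(2)$-monopole equations on $(Y,\ell)$ \cite[Sections 3--4]{Nak}. These are the Seiberg--Witten equations on $K$, restricted to configurations fixed by a combination of $\iota$ with charge conjugation. Their differential forms have coefficients in $\ell$, so the self-dual harmonic ones form $H_t^+\subset\Lambda^-_\R$. A $\mathrm{spin}^{c-}$ structure with characteristic class $\tilde c_1\in H^2(Y;\ell)$ exists when $\tilde c_1\equiv w_2(Y)+w_1(\ell)^2\pmod2$. The right side vanishes, since the canonical bundle of $Y$ is $\ell\otimes\mathbb C$.

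Write $r=(me_0+nf_0,x,-x)$. Then $-2=2mn+2x^2$, so $m$ and $n$ are odd. By Lemma \ref{twisted lattice}, $r=\pi^*\tilde r$ for some $\tilde r\in H^2(Y;\ell)$, and $\tilde r^2=-1$. Take $\tilde c_1=2\tilde r$. The Dirac operator has real index
\[
\tfrac14\bigl(\tilde c_1^2-\sigma(Y)\bigr)=\tfrac14(-4+8)=1,
\]
and reducible solutions have stabilizer $\{\pm1\}$. Since $b^0(Y;\ell)=b^1(Y;\ell)=0$, the expected dimension for a single metric is $1-2=-1$.

In both cases, let $\mu_t$ be a family of self-dual perturbations with compact support in $t$. Let $\mathcal M$ be the space of gauge classes of triples $(t,A,\phi)$ solving
\[
D_A\phi=0,\qquad F_A^{+}=q(\phi)+\mu_t
\]
for the metric $g_t$. Its expected dimension is one.

\begin{lemma}\label{compact}
The space $\mathcal M$ is compact.
\end{lemma}

\begin{proof}
The scalar curvature, the volume and $|\mu_t|$ are bounded independently of $t$. The Weitzenb\"ock formula and the maximum principle give a uniform bound on $|\phi|$, hence on $\|F_A^+\|_{L^2}$. The harmonic part of $F_A^+$ is a fixed nonzero multiple of $r^+(t)$. By Lemma \ref{degree}, solutions occur only over a compact subset of $\R^d$. There the usual compactness theorem applies.
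\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{B}]
A reducible solution exists over $t$ exactly when the harmonic parts of $F_A^+$ and $\mu_t$ agree. It is then unique up to gauge, because the first cohomology vanishes. For generic $\mu$ this condition is cut out transversely, and Lemma \ref{degree} shows that there is an odd number of reducibles.

Adding $d^+\alpha$ to $\mu_t$ changes the reducible connection by $\alpha$ and leaves the harmonic condition unchanged. We can use this to make the Dirac operator surjective at each reducible. Indeed, by unique continuation, a nonzero kernel element and a nonzero cokernel element are both nonzero at some point. Clifford multiplication by a suitable $\alpha$ supported near that point pairs them nontrivially.

At each reducible, the linearization of the parametrized equations in Coulomb gauge is now surjective, with kernel $\ker D_A$. By the equivariant implicit function theorem, a neighborhood of the reducible in $\mathcal M$ is $\mathbb C/S^1$ or $\R/\{\pm1\}$, and so a half-line. For generic $\mu$, the irreducible part of $\mathcal M$ is a smooth $1$-manifold. With Lemma \ref{compact}, this makes $\mathcal M$ a compact $1$-manifold with an odd number of boundary points, which is impossible.
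\end{proof}

\section{Proof of Theorem \ref{C}}

We prove two presentations of integral orthogonal groups, and then verify their relations for diffeomorphisms.

\subsection{Even lattices}

For a unimodular lattice $L$, let $L^{\rm ev}$ be the sublattice of vectors of even square. We say that $M$ has \textbf{level $g$} if $M=L^{\rm ev}$ with $b^\pm(L)\geq g$ and $\operatorname{rank}L\geq2g+3$. For $g\geq1$ such a lattice is $M'\oplus U$, with $M'$ of level $g-1$. Let $G(M)$ be the group of isometries acting trivially on the discriminant group. It equals $\Or(L)$ if $L$ is even. If $L$ is odd, it has index two in $\Or(L)$ and omits the reflections in vectors of square $\pm1$.

Call $x_1,\dots,x_k\in M$ \textbf{unimodular} if pairing with them maps $M$ onto $\Z^k$. Equivalently, they form a basis of a primitive sublattice of $L$ which, if $L$ is odd, contains no characteristic vector. In this section a \textbf{root} is a unimodular vector of square $\pm2$, and a \textbf{frame} is a unimodular sequence with isotropic span. The notation $\langle e,f\rangle$ always means a standard copy of $U$.

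\begin{lemma}\label{basic}
Let $M=M'\oplus\langle e,f\rangle$ have level $g$, and put $G=G(M)$.
\begin{enumerate}
\item If $g\geq1$, then $M$ is spanned by its negative roots.
\item If $g\geq2$, then $G$ is transitive on unimodular vectors of a given square. It is generated by $E(e,M')$ and $\sigma_{e\pm f}$, and also by the reflections in roots. Its commutator subgroup is perfect, and $H_1(G)=\Z_2^2$.
\item If $g\geq k+1$, then $G$ is transitive on frames of length $k$. If $g\geq k+2$, the stabilizer $P$ of such a frame satisfies $H_1(P)\cong H_1(G)$ by inclusion.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $m\in M'$, the vector $v_m=e-(1+\frac12m^2)f+m$ is a negative root, and $v_m+v_{m'}-v_{m+m'}-v_0=(m\cdot m')f$. The products in $M'$ generate $\Z$, since its rank is at least three and its determinant divides four. So the span contains $f$, and hence $e$ and $M'$.

(2) Transitivity is Eichler's criterion \cite[Proposition 3.3]{GHS}. The lattice contains $2U$, and its form has rank at least six modulo $2$ and modulo $3$. By \cite[Theorem 1.7 and Proposition 3.4]{GHS}, the common kernel in $G$ of the determinant and the real spinor norm is then perfect, and is generated by $E(e,M')$ and $E(f,M')$. The remaining claims follow from this, \eqref{two reflections} and (1).

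(3) A frame $e_1,\dots,e_k$ splits off $kU$, with a complement $M''$ of level $g-k$. A further frame vector can be moved into $M''$ by the $E(e_i,M'')$, and then into standard position by (2). This gives transitivity by induction. The stabilizer is generated by $G(M'')$, the $E(e_i,M'')$ and the $E(e_i,e_j)$. The last are commutators of $E(e_i,m)$ and $E(e_j,m')$ with $m\cdot m'=\pm1$. Moreover, each root of $M''$ has the form $\sigma_vm-m$. Hence $H_1(P)=H_1(G(M''))$.
\end{proof}

\subsection{Frame complexes and a first presentation}

Let $I(M)$ be the simplicial complex of unordered frames, and $I_\bullet(M)$ the semisimplicial set of ordered frames.

\begin{lemma}\label{connected}
If $M$ has level $g$, then $I(M)$ and $I_\bullet(M)$ are $(g-3)$-connected.
\end{lemma}

\begin{proof}
Let $n\geq g$ be the Witt index of $L_\Q$. Let $\bar I$ be the complex of bases of primitive isotropic sublattices of $L$. Taking spans maps it to the Tits building of isotropic subspaces. The building is Cohen--Macaulay by the Solomon--Tits theorem, and so are the complexes of partial bases of $\Z^j$ \cite{Maa}. By \cite[Corollary 9.7]{Qui}, $\bar I$ is Cohen--Macaulay of dimension $n-1$. For even $L$ it equals $I(M)$.

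Suppose $L$ is odd. Fix a possibly empty simplex $\alpha$ of $I(M)$, and let $Q$ be its link in $\bar I$, of dimension $j$. Call a simplex $\beta$ of $Q$ bad if the sum of its vertices is characteristic modulo the span of $\alpha$. Each simplex has at most one bad face, and the link $Q'$ of $\alpha$ in $I(M)$ consists of those with none. Thus $Q$ is obtained from $Q'$ by attaching the contractible sets $\beta*\mathrm{Lk}_Q\beta$ along the $(j-2)$-connected sets $\partial\beta*\mathrm{Lk}_Q\beta$. Hence $Q'$ is $(j-2)$-connected.

In either case $I(M)$ is weakly Cohen--Macaulay of dimension $n-2$. The ordered statement follows from \cite[Proposition 2.14]{RWW}.
\end{proof}

\begin{prop}\label{amalgam}
Let $M$ have level $4$, let $v\in M$ be a negative root, and put $M^+=M\oplus\langle e,f\rangle$. Then $G(M^+)$ is generated by $P=E(e,M)\rtimes G(M)$ and $w=\sigma_{e-f}$, subject only to the relations of $P$ and
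\[
w^2=1,\qquad [w,G(M)]=1,\qquad (w\sigma_{v+e})^3=1 .
\]
\end{prop}

\begin{proof}
Let $J$ be the following $2$-complex. Its vertices are those of $I=I(M^+)$, and $x,y$ are adjacent if $x\cdot y=1$. Pairwise adjacent $x,y,z$ span a triangle if they are unimodular, that is, if $z-x-y$ is a root. By Lemma \ref{basic}, $G(M^+)$ is transitive on vertices, ordered edges and ordered triangles. The stabilizers of $e$ and $\{e,f\}$ are $P$ and $G(M)\times\langle w\rangle$. The triangle $\{e,f,e+f+v\}$ gives the last relation. By \cite{Brown}, it remains to show that $J$ is simply connected.

The $J$-neighbors of $e$ are the vectors $x_m=E(e,m)f$ with $m\in M$. Write $M=M'\oplus\langle e',f'\rangle$. Every edge of $I$ is equivalent to $(e,e+e')$, and the common $J$-neighbors of these two vertices are the $x_m$ with $m\perp e'$. Suppose that $m-m'$ is a negative root of $M'$ plus a multiple of $e'$. Then $x_m,x_{m'}$ span a triangle with each of $e$ and $e+e'$. Such differences generate $e'^\perp$.

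Consequently, replacing an edge of $I$ by a path through a common $J$-neighbor is well defined up to homotopy. The three vertices of a triangle of $I$ also have a common $J$-neighbor. We obtain a map from the $2$-skeleton of $I$ to $J$ that is the identity on vertices.

Conversely, every edge of $J$ lies in a triangle, which we may take to be $\{e,x_m,x_{m'}\}$. Two neighbors of $e$ are adjacent in $I$ when their indices differ by a unimodular isotropic vector of $M$. Such vectors span $M$, since every negative root is a difference of two of them. So $x_m$ and $x_{m'}$ are joined by a path in $I$ through neighbors of $e$. Its image is homotopic to the path $x_m,e,x_{m'}$, hence to the given edge. Thus $\pi_1(I)\to\pi_1(J)$ is onto, and Lemma \ref{connected} finishes the proof.
\end{proof}

\subsection{Presentation by conjugation}

\begin{prop}\label{conjugation}
Let $M$ have level $4$. Then $G=G(M)$ is presented by generators $\hat\sigma_v$, one for each root, with relations
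\[
\hat\sigma_v=\hat\sigma_{-v},\qquad\hat\sigma_v^2=1,\qquad\hat\sigma_v\hat\sigma_{v'}\hat\sigma_v=\hat\sigma_{\sigma_v(v')} .
\]
\end{prop}

\begin{proof}
Let $\hat G$ be the group so presented. It maps onto $G$, and conjugation by a lift of $h\in G$ sends $\hat\sigma_v$ to $\hat\sigma_{hv}$. So the kernel $Z$ is central. Let $c\in H^2(G;Z)$ be the class of the extension. Write $M=M'\oplus\langle e,f\rangle$ and $G'=G(M')$. Call a class in $H^2(G;Z)$ \textbf{admissible} if its restriction to $E(e,M')\rtimes G'$ is pulled back from $G'$.

\smallskip
\emph{Step 1: $c$ is admissible.} Let $N\subset\hat G$ be the preimage of $E(e,M')\cong M'$, and write $\bar n\in M'$ for the image of $n\in N$. The group $N$ is generated by $Z$ and the elements $\nu(v)=\hat\sigma_{v+e}\hat\sigma_v$, for negative roots $v\in M'$. The relations give
\[
\hat\sigma_{v+je}=\nu(v)^j\hat\sigma_v,\qquad n\hat\sigma_{v+je}n^{-1}=\hat\sigma_{v+(j-\bar n\cdot v)e}.
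\]
Hence $N$ is abelian. Written additively, it is a $G'$-module with
\begin{equation}\label{module}
\sigma_vn=n+(\bar n\cdot v)\nu(v).
\end{equation}
A reflection in a root of either sign that is orthogonal to $\bar n$ fixes $n$.

Write $M'=M''\oplus\langle x,y\rangle$, and put $\hat x=\nu(v+x)-\nu(v)$ for a negative root $v\in M''$. It is fixed by reflections in roots orthogonal to $x$, hence by $G(M'')$ and $E(x,M'')$. By transitivity it is independent of $v$. From \eqref{two reflections} and \eqref{module} we get
\[
E(x,a)n=n-(\bar n\cdot a)\hat x\qquad\text{if }\bar n\cdot x=0,
\]
first for negative roots $a\in M''$ and then, by additivity, for all $a\in M''$. Define
\[
\hat y=\sigma_{x-y}\hat x,\qquad \hat a=E(x,a)\hat y-\hat y+\tfrac12a^2\hat x .
\]
The preceding formula shows that $a\mapsto\hat a$ is additive. So $\hat x$, $\hat y$ and the $\hat a$ span a complement to $Z$ in $N$. It is preserved by $G(M'')$, $E(x,M'')$ and $\sigma_{x-y}$, which generate $G'$. Dividing by this invariant complement shows that $c$ is admissible.

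\smallskip
\emph{Step 2: admissible classes extend.} Let $G^+=G(M\oplus U)$ act on $I_\bullet(M\oplus U)$, which is $2$-connected. There is one orbit of $i$-simplices for $i\leq3$, with stabilizer $P_i$. Consider the equivariant cohomology spectral sequence, which has $E_1^{i,j}=H^j(P_i;Z)$ for $i\leq3$ and computes $H^*(G^+;Z)$ in degrees at most two.

Let $\rho\colon P_0\to G$ be the projection. By admissibility, $\rho^*c|_{P_1}$ is pulled back along the natural map $P_1\to G'$. Exchanging the two hyperbolic planes does not change this map, so $d_1\rho^*c=0$.

By Lemma \ref{basic}(3), every class in $H^1(P_2;Z)$ is restricted from $G^+$. On classes restricted from $G^+$, the differential $E_1^{1,1}\to E_1^{2,1}$ is an alternating sum of three equal terms. So $E_2^{2,1}=0$. Likewise $d_1$ is injective on $E_1^{3,0}=Z$, being an alternating sum of five equal terms on any $4$-simplex. So $E_2^{3,0}=0$.

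Thus $\rho^*c$ is the restriction of a class on $G^+$, which is again admissible. Iterating, we obtain classes $c_n$ on $G(M\oplus nU)$. If $\langle e_i,f_i\rangle$ are the new planes, then the restriction of $c_n$ to the stabilizer of $(e_1,\dots,e_n)$ is the pullback of $c$.

\smallskip
\emph{Step 3: reduction to a split lattice.} Let $m_1,\dots,m_n$ be a basis of $M$. The vectors $m_i+e_i$ span a second copy of $M$, and together with the $f_i$ they span a lattice $D\cong nU$. Let $G$ act on this copy, and trivially on its orthogonal complement. This defines a homomorphism
\[
j\colon G\to\Or(D)\subset G(M\oplus nU).
\]
Its image fixes every $e_i$, and projecting back to $G$ gives the identity. Hence $j^*c_n=c$.

The commutator subgroup $\Omega$ of $\Or(D)$ is the quotient by $\pm1$ of the simply-connected Chevalley group of type $D_n$ over $\Z$. As $n\geq5$, that group has Schur multiplier $K_2(D_n,\Z)=\Z_2$ \cite{Behr,Stein}. So $H_2(\Omega)$ has order four. Since $\Omega$ is perfect with quotient $\Z_2^2$, the group $H_2(\Or(D))$ has order at most eight.

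Choose three pairs of orthogonal roots of $M$, with signs $(+,+)$, $(-,-)$ and $(+,-)$. Their reflections commute and define three toral classes in $H_2(G)$. Let $H^\pm$ be maximal positive and negative subbundles of the flat bundle over $B\Or(D)$. The classes $w_2(H^+)$, $w_2(H^-)$ and $w_1(H^+)w_1(H^-)$ pair with the images of the three tori as the identity matrix. So these images generate $H_2(\Or(D))$.

The class $c$ vanishes on the three tori, because orthogonal roots give commuting generators of $\hat G$. Therefore $c_n$ vanishes on $H_2(\Or(D))$, and $c$ vanishes on $H_2(G)$. In the exact sequence
\[
H_2(G)\xrightarrow{\ c\ }Z\longrightarrow H_1(\hat G)\longrightarrow H_1(G)=\Z_2^2\longrightarrow0,
\]
the group $H_1(\hat G)$ has order at most four, since $\hat G$ is generated by two conjugacy classes of involutions. Hence $Z=0$.
\end{proof}

\subsection{Twists after one stabilization}

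Let $V$ be a compact simply-connected $4$-manifold bounded by a homology sphere. Form $V_1$ by attaching $(\partial V\times[0,1])\#(S^2\times S^2)$. Let $e,f$ be the classes of the two factors, and let $w_\pm$ be the twists along the diagonal and the antidiagonal. They commute with the image of $\Gamma(V)$.

The diffeomorphisms in the next lemma are Wall's \cite{Wall64}. Formula \eqref{Eichler} lifts a classical identity of Eichler, and it is related to the stable isotopy theorem of \cite{AKMRS}.

\begin{lemma}\label{Wall}
There is a homomorphism $\mathsf E\colon H_2(V)^{\rm ev}\to\Gamma(V_1)$ lifting $E(e,\cdot)$, with $h\mathsf E(a)h^{-1}=\mathsf E(h_*a)$ for $h\in\Gamma(V)$. If $S\subset V$ is a sphere of square $\pm2$ and $u=\mathsf E(\mp[S])$, then in $\Gamma(V_1)$
\begin{equation}\label{Eichler}
(u\tau_Sw_\pm)^3=1,\qquad \tau_S=u\,w_\pm u^{-1}w_\pm u\,w_\pm .
\end{equation}
In particular, the image of $\tau_S$ in $\Gamma(V_1)$ depends only on $[S]$.
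\end{lemma}

\begin{proof}
Let $A=S^2\times\{\mathrm{pt}\}$, and let $V_0$ be its exterior in $V_1$. Surgery on $A$ returns $V$, so $V_0$ is also the exterior of a circle in a collar of $V$. Let $N\subset\Gamma(V_1)$ be the image of the kernel of $\Gamma(V_0)\to\Gamma(V)$. It is normalized by $\Gamma(V)$. By isotopy extension, $N$ is the image of $\pi_1\Emb(S^1\times D^3,V)$.

Taking the class of the swept-out torus gives an isomorphism $\pi_1\Emb(S^1,V)\cong H_2(V)$ \cite{Kos}. A loop with class $a$ lifts to a loop of framed circles exactly when $w_2(a)=0$. Two lifts differ at most by a full rotation of $D^3$. This rotation is trivial in $\Gamma(V_1)$, since it extends over the neighborhood $S^2\times D^2$ of $A$.

The diffeomorphism associated with $a$ fixes $e$ and acts trivially on $e^\perp/e$. It changes $f$, which is a capped spanning disk of the circle, by $\pm a$ modulo $e$. So it acts as $E(e,\pm a)$. Thus $N$ maps isomorphically onto $E(e,H_2(V)^{\rm ev})$. Let $\mathsf E$ be the inverse. Its equivariance follows from this injectivity.

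Now tube $S$ to a parallel copy of $A$, along an arc that avoids $A$, the diagonal and the antidiagonal. This gives a sphere $S'\subset V_0$ of class $[S]+e$. After surgery the parallel copy bounds a $3$-ball, so $S'$ is isotopic to $S$ in $V$. Hence $\tau_{S'}\tau_S\in N$, and \eqref{two reflections} gives $\tau_{S'}=u\tau_S$.

The sphere $S'$ meets the diagonal and the antidiagonal once each, so the first identity is the braid relation. The second follows from it, because $\tau_S$ inverts $u$ and commutes with $w_\pm$.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{C}]
If $X$ is closed, remove a ball. The lattice $M=H_2(X_1)^{\rm ev}$ has level $4$. By Lemma \ref{basic}(2) and Lemma \ref{Wall} for $V=X$, every element of $G(M)$ is induced by a diffeomorphism of $X_1$. So every root $v\in M$ is represented by a sphere $S\subset X_1$.

Now apply Lemma \ref{Wall} with $V=X_1$. The element $\hat\sigma_v=\tau_S\in\Gamma(X_2)$ depends only on $v$. Since $\tau_S\tau_{S'}\tau_S=\tau_{\tau_S(S')}$, these elements satisfy the relations of Proposition \ref{conjugation}. We obtain a homomorphism $s\colon G(M)\to\Gamma(X_2)$ with values in the image of $\Gamma(X_1)$.

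Together with $\mathsf E$, it defines a homomorphism on $E(e,M)\rtimes G(M)$. The involution $w_-$ commutes with $s(G(M))$, and \eqref{Eichler} gives the last relation of Proposition \ref{amalgam}. Hence $s$ extends to a section over $G(M\oplus U)$. Its image contains all the required twists. If $X$ is spin, this proves the theorem.

If $X$ is not spin, then $X_1\cong X\#\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$ \cite{Wall64}. Complex conjugation on the last summand, isotoped to fix a ball, defines $\theta\in\Gamma(X_1)$. Its square is a power of the boundary twist of that summand. This twist is trivial because of the circle action, so $\theta^2=1$. The element $\theta$ normalizes $s(G(M))$ and $\mathsf E(M)$, and it commutes with $w_-$. It acts as a reflection in a class of square $-1$. So $\theta$ and the image of $s$ generate a subgroup that maps isomorphically onto $\Or(H_2(X_2))$.
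\end{proof}

\end{document}
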